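\documentclass[11pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{lmm}{Lemma}
\newtheorem{hyp}{Hypothesis}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dperp}{\partial_\perp}

\title{Complete almost K\"ahler metrics in every conformal class\\ of an open four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Riemannian metric on an oriented four-manifold is conformal to an almost K\"ahler metric exactly when it carries a closed self-dual two-form without zeros. On closed manifolds this is a strong restriction. On open manifolds, Gromov's theorem provides symplectic forms, but these are not self-dual for a prescribed metric. Runge approximation provides closed self-dual forms, but these may vanish along curves that no small perturbation removes. We prove that both requirements can always be met: every conformal class on a connected, non-compact, oriented four-manifold contains a complete almost K\"ahler metric. The cohomology class of the symplectic form and the homotopy class of the almost complex structure can be prescribed. The proof relies on exponentially growing waves, concentrated on parallel hypersurfaces and normalized so that neighboring waves never cancel.
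\end{abstract}

\section{Introduction}

Closed self-dual two-forms are the four-dimensional counterpart of holomorphic one-forms on a Riemann surface: they solve a first order elliptic system that depends only on the conformal structure. On a closed Riemann surface of genus at least two, every holomorphic one-form has zeros. Gunning and Narasimhan showed that every open Riemann surface carries one without zeros \cite{GN}, and Kusunoki and Sainouchi showed that its periods can be prescribed \cite{KS}. These results were later extended to Stein manifolds \cite{For}. Their proofs use the fact that holomorphic functions can be multiplied and composed.

In dimension four the absence of zeros has a geometric meaning. Let $(M,g)$ be an oriented Riemannian four-manifold, and consider the problem
\begin{equation}\label{pb}
d\omega=0,\qquad *\omega=\omega,\qquad \omega\neq0\ \text{ at every point of }M .
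\end{equation}
A solution is a symplectic form, and $|\omega|\,g$ is an almost K\"ahler metric with fundamental form $\omega$. Conversely, every almost K\"ahler metric which is conformal to $g$ and induces the given orientation arises in this way. On closed manifolds there are obstructions to \eqref{pb} coming from Seiberg--Witten theory \cite{Tau}, and for a generic metric closed self-dual forms can be found whose zero set is a union of circles \cite{LeB,Hon}. Solvability also depends on the conformal class: Bishop and LeBrun found almost K\"ahler anti-self-dual metrics that deform, among anti-self-dual metrics, to conformal classes for which \eqref{pb} has no solution \cite{BL}.

On open manifolds each half of the problem is understood. Gromov proved that every almost complex structure is homotopic to one compatible with a symplectic form, in any given cohomology class \cite{Gro,EM}. The conformal structure is an output of this construction and cannot be prescribed. For a given metric, the approximation theorem of Lax and Malgrange \cite{Lax,Mal} produces many closed self-dual forms. Approximation combined with general position, as in the work of Greene and Wu on harmonic functions \cite{GW}, removes degeneracies whose codimension exceeds the dimension. Here the zeros have codimension three, so they are stable. To our knowledge the solvability of \eqref{pb} was open even for an arbitrary smooth metric on $\R^4$.

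In this article we solve \eqref{pb} on every connected non-compact oriented four-manifold, for every metric. The only data required are those of Gromov's theorem, and the metric $|\omega|g$ can moreover be made complete. The precise statement is Theorem \ref{main}. The argument goes through the following steps.
\begin{enumerate}
\item Construction of an exponentially growing solution without zeros
\begin{enumerate}
\item Build one wave concentrated on a hypersurface (Section \ref{sec:wave}).
\item Choose a common growth rate for a stack of such waves (Subsection \ref{ssec:all}).
\item Place the hypersurfaces where two waves have the same size (Subsection \ref{ssec:odd}).
\item Correct the sum into an exact solution (Subsection \ref{ssec:sum}).
\end{enumerate}
\item Non-vanishing properties
\begin{enumerate}
\item Show that this solution cannot cancel a suitable background form (Subsection \ref{ssec:ref}).
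\item Extend a solution of \eqref{pb} along a hypersurface (Subsection \ref{ssec:hyp}).
\item Extend it across a collar (Subsection \ref{ssec:collar}).
\item Exhaust the manifold (Subsection \ref{ssec:gen}).
\end{enumerate}
\end{enumerate}
Several ingredients are borrowed. The individual waves are Gaussian beams \cite{Ral}. Sums of waves that dominate in turn are classical in counterexamples to unique continuation \cite{Pli,AB}. The alternation of handles and collars is the usual scheme of Oka theory, see \cite{For}, and completeness is obtained by making every path either long or expensive, as in \cite{JX}. The new points are the normalization of Subsection \ref{ssec:odd}, which prevents cancellation, and the reduction of a collar to the following model situation.

\begin{hyp}\label{hyp}
The metric $g$ is defined on $I\times N$, where $I$ is an open interval containing $0$, with coordinate $x$, and $N$ is an oriented three-manifold without boundary. The field $\partial_x$ is orthogonal to $N$. A function $t:N\to\R$ without critical points is given, such that
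\begin{itemize}
\item no level set of $t$ has a compact component,
\item the oriented plane bundle $\ker dt\subset TN$ is trivial.
\end{itemize}
\end{hyp}

All data are $\mathcal C^\infty$. We write $\Lambda^\pm$ for the bundles of self-dual and anti-self-dual two-forms, $\gamma^\pm$ for the components of a two-form $\gamma$, and $d^-a=(da)^-$. The scalar product on $\Lambda^+$ is normalized so that $e^1\wedge e^2+e^3\wedge e^4$ has norm one in an oriented orthonormal coframe. The metric is extended bilinearly to complex covectors. The operator
$$P:=d^-d^*$$
on sections of $\Lambda^-$ is one half of the Hodge Laplacian $\Delta$, and $dd^*\Sigma$ is self-dual if and only if $P\Sigma=0$. We fix a cutoff function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The published results used in the proofs are stated in Appendices \ref{app:ell} and \ref{app:top}.

\section{Construction of a wave}\label{sec:wave}

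Hypothesis \ref{hyp} is in force until the end of Subsection \ref{ssec:ref}. Self-duality is conformally invariant, so we assume there that $|dx|=1$. Since $\ker dt$ is trivial, there is an oriented orthonormal coframe $e^1=dx$, $e^2=dt/|dt|$, $e^3$, $e^4$, with dual frame $(e_i)$. We set
$$\alpha_1=e^1+ie^2,\quad \alpha_2=e^3+ie^4,\quad \Omega=\alpha_1\wedge\alpha_2,\quad \nu=e^1\wedge e^2+e^3\wedge e^4,\quad \dperp=e_3+ie_4 .$$
The forms $\re\Omega$, $\im\Omega$, $\nu$ are an orthonormal frame of $\Lambda^+$, and $\bar\alpha_1\wedge\alpha_2$ is anti-self-dual.

Fix a compact set $Q=[-x_0,x_1]\times N_0\subset I\times N$, with $x_0,x_1>0$. Estimates are understood on a relatively compact product neighborhood of $Q$, which may be reduced finitely many times. Fix also a vector field $\partial_t$ on $N$ with $dt(\partial_t)=1$. We call the hypersurface $\{t=\tau\}$ a \emph{sheet}. Using the flow of $\partial_t$, a nearby point is written $(x,w,s)$, where $(x,w)$ lies on the sheet and $s=t-\tau$.

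The waves will grow like $e^{\lambda\varphi(x)}$. In this section we only assume that $\varphi'>0$ and that $k>0$, where
\begin{equation}\label{hk}
h:=\frac{\varphi'}{|dt|},\qquad k:=\frac{\partial_xh}{2|dt|}.
\end{equation}
The small parameter is $\delta$, and
$$\lambda=\mu\,\delta^{-2}\log(1/\delta),$$
with a constant $\mu\ge1$ to be fixed later. In particular $\lambda^{-1}\le\delta^2$.

\subsection{From the equation to a triangular system}

For a complex function $\phi$, with $\zeta=d\phi$, and a complex anti-self-dual form $\sigma$, we have
\begin{equation}\label{conj}
e^{-\lambda\phi}\Delta(e^{\lambda\phi}\sigma)=-\lambda^2g(\zeta,\zeta)\sigma-\lambda(2\nabla_\zeta+\operatorname{div}\zeta)\sigma+\Delta\sigma .
\end{equation}
We cancel the Taylor expansion of the right hand side along a sheet. As for Gaussian beams \cite{Ral} and generalized plane waves \cite{IGS}, the equations are triangular when the unknowns are ordered by degree.

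\begin{lmm}\label{lm:taylor}
Let $m\ge3$, and let $f$ be a complex function on the sheet $\{t=\tau\}$, sufficiently $\mathcal C^1$-close to $\varphi$. There are a function $\phi$ and complex anti-self-dual forms $\sigma_0,\dots,\sigma_m$, whose components are polynomials of degree $m$ in $s$, such that, with $\sigma_{-1}=0$,
$$g(\zeta,\zeta)=O(s^m),\qquad (2\nabla_\zeta+\operatorname{div}\zeta)\sigma_n=\Delta\sigma_{n-1}+O(s^m)\quad(0\le n\le m).$$
On the sheet, $\phi=f$, $\sigma_0=-\bar\alpha_1\wedge\alpha_2/(2\varphi'^2)$, and $\sigma_n=0$ for $n\ge1$. The coefficients are smooth functions of the point and of finitely many derivatives of $f$. If $f=\varphi$, then $\partial_s\phi=ih$ on the sheet.
\end{lmm}

\begin{proof}
Write $\phi=f+\sum_{l=1}^m\phi_ls^l$. The constant term of $g(\zeta,\zeta)$ is $g(df+\phi_1dt,df+\phi_1dt)$. For $f=\varphi$ it has the simple root $\phi_1=ih$, and we take the nearby root. For $1\le l<m$, the coefficient of $s^l$ is
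$$2(l+1)\,g(df+\phi_1dt,dt)\,\phi_{l+1}$$
plus an expression in $f,\phi_1,\dots,\phi_l$ and their derivatives. The factor $g(df+\phi_1dt,dt)$ is close to $ih|dt|^2\ne0$, so this determines $\phi_{l+1}$. In the equation for $\sigma_n$, the coefficient of $s^l$ contains the coefficient of $s^{l+1}$ in $\sigma_n$ multiplied by the same factor, and no higher coefficient of $\sigma_n$. We solve for increasing $n$, and for each $n$ for increasing $l$.
\end{proof}

\begin{dfn}\label{df:wave}
Let $\psi,\rho$ be real functions on the sheet $\{t=\tau\}$, bounded in $\mathcal C^\infty$ independently of $\delta$. Apply Lemma \ref{lm:taylor} to $f=\varphi+i\delta\psi+\delta^2\rho$. The \emph{wave} with data $(\tau,\psi,\rho)$ is
$$\Sigma=\lambda^{-2}\chi(2s/s_0)\,e^{\lambda\phi}\sum_{n=0}^m\lambda^{-n}\sigma_n ,$$
where $s_0>0$ is small and independent of $\delta$. Its \emph{polarization} $\Xi$ is defined by $(dd^*\Sigma)^+=e^{\lambda\phi}\,\Xi$.
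\end{dfn}

The polarization and its derivatives are bounded independently of $\delta$.

\subsection{Modulus and polarization}

\begin{lmm}\label{lm:mod}
For $s=\delta u$ with $u$ bounded,
\begin{align}
\phi&=\varphi+i\delta(\psi+hu)+O(\delta^2),\label{ph}\\
\re\phi&=\varphi+\delta^2\Big(\rho-\frac{u\,\partial_x\psi}{|dt|}-ku^2\Big)+O(\delta^3),\label{mod}
\end{align}
and these expansions can be differentiated in $(x,w,u)$. If $s_0$ and $\delta$ are small, then
\begin{equation}\label{gauss}
\re\phi\le\varphi+C_1\delta^2-c_1s^2\qquad(|s|\le s_0),
\end{equation}
where $C_1,c_1>0$ depend only on $k$, $|dt|$ and the supremum of $|\rho|+|\partial_x\psi|$. For every $l$,
\begin{equation}\label{res}
\|e^{-\lambda\varphi}P\Sigma\|_{\mathcal C^l}=O\big(\delta^{-C_1\mu}\lambda^{l-m/2}\big).
\end{equation}
\end{lmm}

\begin{proof}
Write $\phi_1=ih+\delta\phi_1'+O(\delta^2)$. At first order in $\delta$, the equation for $\phi_1$ reads
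$$2i\varphi'\partial_x\psi+2ih|dt|^2\phi_1'-2h\,g(d\psi,dt)=0,$$
so $\re\phi_1'=-\partial_x\psi/|dt|$. For $\delta=0$, the imaginary part of the coefficient of $s$ in $g(\zeta,\zeta)$ is $2\varphi'\partial_xh+4h|dt|^2\re\phi_2$. Hence $\re\phi_2=-k+O(\delta)$. This gives \eqref{ph}, \eqref{mod} and \eqref{gauss}.

By \eqref{conj}, $e^{-\lambda\phi}P\Sigma$ is the sum of a term $O(s^m)$, a term $O(\lambda^{-m})$, and a bounded term supported in $|s|\ge s_0/2$. Now \eqref{res} follows from \eqref{gauss}, from $e^{\lambda\delta^2}=\delta^{-\mu}$, and from $|s|^ne^{-c_1\lambda s^2}=O(\lambda^{-n/2})$.
\end{proof}

The real part of a wave rotates in a plane close to $\nu^\perp\subset\Lambda^+$. The next lemma measures the angle between the planes of two neighboring waves.

\begin{lmm}\label{lm:pol}
Let $B$ be the wave with data $(\tau,\psi,\rho)$, and $A$ the wave with data $(\tau\pm\delta,0,0)$. Between their sheets,
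$$\Xi_A=\Omega+O(\delta),\qquad \Xi_B=p\,\Xi_A+q\,\nu+q'\,\overline{\Xi_A},$$
with
\begin{equation}\label{pq}
p=1+O(\delta),\qquad q=-\frac{\delta}{\varphi'}\,\dperp(\psi\pm h)+O(\delta^2),\qquad q'=O(\delta^2).
\end{equation}
\end{lmm}

\begin{proof}
For either wave, $\Xi=-(\zeta\wedge\iota_\zeta\sigma_0)^++O(\lambda^{-1})$. The anti-self-dual part of $\zeta\wedge\iota_\zeta\sigma_0$ is $\frac12g(\zeta,\zeta)\sigma_0=O(\delta^m)$. It follows that $\zeta\wedge\Xi=O(\delta^2)$. Since $\zeta=\varphi'\alpha_1+O(\delta)$, it also follows that $\Xi=\Omega+O(\delta)$. Thus $p-1$, $q$ and $q'$ are $O(\delta)$, and
$$(\zeta_B-\zeta_A)\wedge\alpha_1\wedge\alpha_2+\frac{i\varphi'}2\,q\;\alpha_1\wedge\alpha_2\wedge\bar\alpha_2+\varphi'q'\,\alpha_1\wedge\bar\alpha_1\wedge\bar\alpha_2=O(\delta^2).$$
The component along $\alpha_1\wedge\bar\alpha_1\wedge\bar\alpha_2$ gives $q'=O(\delta^2)$. The component along $\alpha_1\wedge\alpha_2\wedge\bar\alpha_2$ gives
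$$\dperp(\phi_B-\phi_A)+i\varphi'q=O(\delta^2).$$
By \eqref{ph}, $\phi_B-\phi_A=i\delta(\psi\pm h)+O(\delta^2)$. This can be differentiated along $\dperp$, which is tangent to the sheets.
\end{proof}

\section{Normalization}\label{sec:norm}

We now place a wave $\Sigma_j$ on each sheet $\{t=j\delta\}$ that meets the region under consideration. Where two neighbors have the same modulus, their main components do cancel at some points. What remains there is the small component $q\nu$ of Lemma \ref{lm:pol}. The purpose of the normalization is to give this remainder a positive sign.

\subsection{Choices common to all waves}\label{ssec:all}

A constant $C_0\ge1$ is given. It will be the aperture of a cone in Subsection \ref{ssec:ref}. The weight is defined by
$$\varphi(0)=0,\qquad \log\varphi'(x)=A_0x+\arctan(A_1x),\qquad A_1\ge0 .$$
We first fix $A_0$ so large that $k>0$ and that the convexity condition \eqref{convex} of Appendix \ref{app:ell} holds. This is possible uniformly in $A_1$, because $\varphi''\ge A_0\varphi'$ and $\nabla^2\varphi=\varphi''dx^2+\varphi'\nabla^2x$. The functions $\varphi'$, $1/\varphi'$ and $\dperp h$ are then bounded independently of $A_1$.

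A level surface of $t$ in $N$ has no compact component. By Phillips' theorem it carries a function $\psi^0(w)$ without critical points, whose differential is homotopic to the restriction of $e^3$ through nowhere vanishing forms. On the corresponding sheet we can therefore write
\begin{equation}\label{arg}
\dperp\psi^0=|\dperp\psi^0|\,e^{i\vartheta},\qquad \vartheta\text{ a smooth real function of }(x,w).
\end{equation}
The same $\psi^0$ serves for all nearby levels, so by compactness finitely many such functions serve for all sheets. Multiplying them by a large constant, independent of $A_1$, we obtain
\begin{equation}\label{dom}
|\dperp h|\le\tfrac12|\dperp\psi^0| .
\end{equation}
Finally, $\partial_xh\to\infty$ on $\{x=0\}$ as $A_1\to\infty$. We fix $A_1$, and then $\epsilon_0\in(0,x_0/2)$, such that
\begin{equation}\label{steep}
\partial_xh\ge6C_0\,|\dperp\psi^0|\qquad\text{for }|x|\le\epsilon_0 .
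\end{equation}

\subsection{Choices specific to each wave}\label{ssec:odd}

For even $j$, the wave $\Sigma_j$ has data $(j\delta,0,0)$. Let $j$ be odd, $\tau=j\delta$, and $u=(t-\tau)/\delta$. Denote by $\psi^0,\vartheta$ the functions selected above for this sheet, and by $A_\pm$ the even waves on the sheets $\tau\pm\delta$. Set
$$c_*=\tfrac12\inf h,\qquad u_*=1-c_*/h\in[\tfrac12,1),\qquad n_*=\lfloor\lambda\delta c_*/2\pi\rfloor .$$
We define two \emph{walls} $W_\pm$ by
\begin{equation}\label{wall}
\lambda\im\phi_{A_\pm}+\vartheta=\mp2\pi n_* .
\end{equation}
By \eqref{ph}, $\im\phi_{A_\pm}=\delta h(u\mp1)+O(\delta^2)$. So $W_\pm$ is a graph $u=\pm u_*+O(\delta)$ over the sheet, with a remainder $O(\delta)$ in $\mathcal C^\infty$. There is exactly one wall between two consecutive sheets, and its distance to each of them is at least a fixed multiple of $\delta$.

\begin{lmm}\label{lm:tune}
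There are real functions $\psi=\psi^0+O(\delta)$ and $\rho=k(2u_*-1)+O(\delta)$, with remainders in $\mathcal C^\infty$, such that the wave $B$ with data $(\tau,\psi,\rho)$ satisfies
$$\log\big|p_\pm\,e^{\lambda(\phi_B-\phi_{A_\pm})}\big|=o(\delta)\qquad\text{on }W_\pm .$$
Here $p_\pm$ is the coefficient $p$ of Lemma \ref{lm:pol} for the pair $(A_\pm,B)$.
\end{lmm}

\begin{proof}
The walls do not depend on $(\psi,\rho)$. Let $\mathcal F_\pm(\psi,\rho)$ be the quantity to be estimated, divided by $\lambda\delta^2$. By \eqref{mod} and \eqref{pq},
$$\mathcal F_\pm(\psi,\rho)=\rho\mp\frac{u_*\,\partial_x\psi}{|dt|}-k(2u_*-1)+\delta\,\mathcal G_\pm(\psi,\rho).$$
By Lemma \ref{lm:taylor} and Taylor's formula in $\delta$, $\mathcal G_\pm$ is a smooth function of $(x,w)$ and of finitely many derivatives of $(\psi,\rho)$, with bounds independent of $\delta$.

The pair $\psi^0$, $\rho^0=k(2u_*-1)$ cancels the leading terms. Define $(\psi^1,\rho^1)$ by
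$$\rho^1\mp\frac{u_*\,\partial_x\psi^1}{|dt|}=-\mathcal G_\pm(\psi^0,\rho^0),\qquad \psi^1|_{x=0}=0 .$$
The sum of the two equations gives $\rho^1$. Their difference gives $\psi^1$ after an integration in $x$. Both functions are bounded in $\mathcal C^\infty$, and $\mathcal F_\pm(\psi^0+\delta\psi^1,\rho^0+\delta\rho^1)=O(\delta^2)$. Since $\lambda\delta^4=o(\delta)$, the result follows.
\end{proof}

For odd $j$ we let $\Sigma_j$ be this wave. As $\partial_x\psi=O(\delta)$, \eqref{mod} gives for every $j$
\begin{equation}\label{slope}
\partial_t\re(\phi_{j+1}-\phi_j)=2k\delta+O(\delta^2)\qquad\text{where }t-j\delta=O(\delta).
\end{equation}
Moreover $\re(\phi_{j+1}-\phi_j)=O(\delta^3)$ on the wall between the sheets $j$ and $j+1$.

\subsection{The sum of the waves}\label{ssec:sum}

We write $E_j=e^{\lambda\phi_j}$.

\begin{lmm}\label{lm:sum}
The constants $\mu$ and $m$ can be chosen so that, for small $\delta$, there is a real one-form $a_1$ near $Q$ with $d^-a_1=0$ and the following properties. At a point of $Q$ with $j\delta\le t\le(j+1)\delta$, setting $E=\max(|E_j|,|E_{j+1}|)$,
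\begin{equation}\label{two}
da_1=\re(E_j\Xi_j+E_{j+1}\Xi_{j+1})+O(\delta^2E).
\end{equation}
For a constant $C$ independent of $\delta$, we have $E\ge\delta^Ce^{\lambda\varphi}$, and the derivatives of $a_1$ of order at most two are bounded by $\delta^{-C}e^{\lambda\varphi}$.
\end{lmm}

\begin{proof}
By \eqref{mod}, $\re\phi_j\ge\varphi-C_2\delta^2$ at such a point, so $E\ge\delta^{C_2\mu}e^{\lambda\varphi}$. We claim that any other wave $\Sigma_l$ whose support contains the point satisfies
$$\re\phi_l\le\max(\re\phi_j,\re\phi_{j+1})-c_2\delta^2 .$$
If $|l-j|$ exceeds a fixed integer, this follows from \eqref{gauss}. For the remaining $l\ge j+2$, the point precedes the wall between the sheets $l-1$ and $l$ by at least a fixed multiple of $\delta$. Hence $\re\phi_l\le\re\phi_{l-1}-c_2\delta^2$ by \eqref{slope}. The case $l\le j-1$ is symmetric.

The positive constants $C_1,C_2,c_2$ do not depend on $\mu$ and $m$, provided $\delta$ is small. Fix $\mu\ge3/c_2$. There are $O(1/\delta)$ waves, so the sum of the terms $E_l\Xi_l$ with $l\ne j,j+1$ is $O(\delta^2E)$.

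By \eqref{solve} there is a solution $\Sigma'$ of $P\Sigma'=-\sum_lP\Sigma_l$, and by \eqref{res} the derivatives of $\Sigma'$ of order at most three are $O(\delta^{C_2\mu+2}e^{\lambda\varphi})$ if $m$ is large enough. Set $a_1=\re d^*(\Sigma'+\sum_l\Sigma_l)$. Then $da_1$ is self-dual, so it equals the sum of the self-dual parts of its terms. This gives \eqref{two}. The upper bound on $a_1$ follows from \eqref{gauss}.
\end{proof}

\section{Non-vanishing properties}\label{sec:nv}

\subsection{The product case}\label{ssec:ref}

The form $da_1$ is negligible for $x<0$ and very large for $x>0$. In the transition it must not cancel the form to which it is added. This is expressed with the conformally invariant cone
$$\mathcal K=\{\gamma\in\Lambda^+:\ |\gamma|\le C_0\langle\gamma,\nu\rangle\},$$
which contains $0$.

\begin{prop}\label{prop:prod}
Assume Hypothesis \ref{hyp}, and let $Q$ and $C_0\ge1$ be given. For every sufficiently small $\epsilon>0$ and every $\Gamma>0$, there is a one-form $a_1$ near $Q$ with $d^-a_1=0$ such that, on $Q$,
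\begin{enumerate}
\item[(i)] $\|a_1\|_{\mathcal C^2}\le1/\Gamma$ on $\{x\le-\epsilon\}$,
\item[(ii)] $-da_1\notin\mathcal K$ at every point of $\{|x|\le\epsilon\}$,
\item[(iii)] $|da_1|\ge\Gamma$ on $\{x\ge\epsilon\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\epsilon\le\epsilon_0$, and take $a_1$ from Lemma \ref{lm:sum} with $\delta$ small. Property (i) holds because $\varphi(-\epsilon)<0$.

Suppose that (ii) or (iii) fails at some point. Let $A$ be the even wave and $B$ the odd wave appearing in \eqref{two}. Then
\begin{equation}\label{zero}
\gamma+\re(E_A\Xi_A+E_B\Xi_B)=O(\delta^2E)
\end{equation}
for some $\gamma\in\mathcal K$. If (iii) fails we can and do take $\gamma=0$, since $\Gamma\le\delta^2E$ for $x\ge\epsilon$ and small $\delta$.

Write $\gamma=\re(\gamma_1\Xi_A)+\gamma_2\nu$ with $\gamma_1\in\mathbb C$ and $\gamma_2\in\R$. As $\Xi_A=\Omega+O(\delta)$, we have $\gamma_2\ge0$ and $|\gamma_1|\le2C_0\gamma_2$. By Lemma \ref{lm:pol}, equation \eqref{zero} splits into
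\begin{equation}\label{split}
\gamma_1+E_A+pE_B=O(\delta^2E),\qquad \gamma_2+\re(qE_B)=O(\delta^2E).
\end{equation}
By \eqref{pq} and \eqref{dom}, $|q|\le\frac32\delta|\dperp\psi^0|/\varphi'+O(\delta^2)$. The second equation in \eqref{split} thus bounds $\gamma_2$, hence $\gamma_1$. Using \eqref{steep} if $|x|\le\epsilon$, and $\gamma=0$ otherwise, we get
$$|\gamma_1|\le\Big(\frac{\partial_xh}{2\varphi'}\,\delta+O(\delta^2)\Big)E=\Big(\frac kh\,\delta+O(\delta^2)\Big)E .$$
The first equation in \eqref{split} now gives
\begin{equation}\label{near}
E_B=-(1+O(\delta))E_A,\qquad \big|\log|pE_B/E_A|\big|\le\frac kh\,\delta+O(\delta^2).
\end{equation}

Move along $\partial_t$ from our point to the wall between $A$ and $B$. There the function $\log|pE_B/E_A|$ is $o(\delta)$, by Lemma \ref{lm:tune}. By \eqref{slope} its derivative is $\pm\lambda\delta(2k+o(1))$, since $\partial_tp$ is bounded. The derivative of $\lambda\im\phi_A$ is $\lambda(h+o(1))$. By \eqref{near}, $\lambda\im\phi_A$ therefore changes by at most $\frac12+o(1)<\frac\pi6$ along the way. In view of \eqref{wall}, at our point
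$$|\arg(e^{i\vartheta}E_A)|\le\pi/6 .$$
By \eqref{pq}, \eqref{arg} and \eqref{dom}, the argument of $-q$ is within $\pi/6+o(1)$ of $\vartheta$, and $|q|\ge c\delta$. With the first relation in \eqref{near}, this shows that $|\arg(qE_B)|\le\pi/3+o(1)$. Hence $\re(qE_B)\ge c'\delta E$ with $c'>0$. Since $\gamma_2\ge0$, this contradicts the second equation in \eqref{split}.
\end{proof}

\subsection{Extension along a hypersurface}\label{ssec:hyp}

From now on $(M,g)$ is connected, non-compact, oriented and without boundary, and a class $\mathfrak c\in H^2(M;\R)$ is given. Since $P$ is surjective (Appendix \ref{app:ell}), any representative of $\mathfrak c$ becomes self-dual after adding a form $dd^*\Sigma$. We fix a closed self-dual form $\beta\in\mathfrak c$.

\begin{dfn}
A \emph{domain} is a compact four-dimensional submanifold of $M$ with smooth boundary, possibly empty or disconnected. A compact set is \emph{Runge} if its complement has no relatively compact component.

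A \emph{formal solution} is a section of $\Lambda^+$ over $M$ without zeros. It is \emph{holonomic} near a compact set if it has the form $\beta+da$ on a neighborhood of that set. A homotopy of formal solutions starting at $\eta$ is \emph{$\varsigma$-small} on $K$ if it stays within $\varsigma$ of $\eta$ on $K$.
\end{dfn}

For a hypersurface $H$, the pull-back $\Lambda^+\to\Lambda^2T^*H$ is an isomorphism at each point. We denote it by $\omega\mapsto\omega|_H$. The hypersurfaces below are compact and two-sided, and may have corners.

\begin{lmm}\label{lm:attach}
Let $\omega=\beta+da$ be self-dual near a domain $K$. Let $a_H$ be a one-form on a hypersurface $H$, equal to $a|_H$ near $H\cap K$. There are self-dual forms $\omega'=\beta+da'$, each defined near $K\cup H$, which approximate $\omega$ in $\mathcal C^1(K)$ while $\omega'|_H$ approximates $\beta|_H+da_H$ in $\mathcal C^1(H)$. If $K\cup H$ is Runge, $a'$ can be defined on all of $M$.
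\end{lmm}

\begin{proof}
Enlarge $H$ slightly, and let $s$ be a defining function for it. Choose $\tilde a$ equal to $a$ near $K$ with $\tilde a|_H=a_H$. Suppose that $d^-\tilde a=s^l\gamma$ near $H$, which is true for $l=0$. The bundle map $b\mapsto(ds\wedge b)^-$ is onto, so there is a one-form $b$, vanishing near $K$, with $(ds\wedge b)^-=\gamma$ along $H$. Subtracting $s^{l+1}b/(l+1)$ from $\tilde a$ increases $l$ by one and does not change $\tilde a|_H$.

We may thus assume that $d^-\tilde a=O(s^3)$. Then $\chi(s/\varepsilon)\,d^-\tilde a$, cut off at the edge of the enlarged hypersurface, equals $d^-\tilde a$ near $K\cup H$ and is $O(\varepsilon)$ in $\mathcal C^2$. By \eqref{dir} it is $d^-$ of a form which is $O(\varepsilon)$ in $\mathcal C^2$. Subtracting this form from $\tilde a$ gives $a'$. The last assertion follows from the Lax--Malgrange theorem.
\end{proof}

\begin{prop}\label{prop:handle}
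Let a formal solution $\eta$ be holonomic near a domain $K$, and let a handle of index $l\le3$ be attached to $K$ in $M$. For every $\varsigma>0$ there is a homotopy, $\varsigma$-small on $K$, from $\eta$ to a formal solution that is holonomic near the union of $K$ and the core of the handle.
\end{prop}

\begin{proof}
Thicken the core $D^l$ to the hypersurface $H=D^l\times D^{3-l}$ inside the handle. Consider the open differential relation $\beta|_H+da_H\ne0$ for one-forms on $H$. In a principal subspace, $da_H$ varies by $\xi\wedge b$, with a fixed covector $\xi\ne0$ and an arbitrary covector $b$. The forbidden set of $b$ is empty or an affine line in $\R^3$. The relation is therefore ample, as in \cite{McD}.

The form $\eta|_H$ yields a formal solution of this relation, holonomic near $H\cap K$. By Gromov's theorem it is homotopic, relative to a neighborhood of $H\cap K$, to a genuine solution $a_H$. Apply Lemma \ref{lm:attach}. The resulting $\omega'$ has no zero near $K\cup H$. Over $K\cup H$ it is homotopic to $\eta$ by a homotopy which is small on $K$. The homotopy extension property concludes the proof.
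\end{proof}

\subsection{Extension across a collar}\label{ssec:collar}

To add the form of Proposition \ref{prop:prod} to a symplectic form $\omega_0$, we need $\langle\omega_0,\nu\rangle>0$ on $\{x=0\}$, that is, $dx\wedge dt\wedge\omega_0>0$. This says that $t$ increases along the characteristics of $\omega_0$ on $\{x=0\}$, which is impossible on a closed hypersurface. We will therefore attach thin fins to the boundary of our domain. They lead all characteristics out of the region of interest.

\begin{lmm}\label{lm:section}
Let $X$ be a vector field without zeros on a closed oriented three-manifold $Y$. There are a compact embedded surface $D\subset Y$ transverse to $X$, a compact set $D'$ in the interior of $D$, and $T>0$, such that
\begin{itemize}
\item every orbit segment of duration $T$ meets $D'$,
\item the restriction $H^2(Y)\to H^2(Y\setminus D')$ is zero, with integer or real coefficients.
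\end{itemize}
\end{lmm}

\begin{proof}
Take a link $C$ whose components generate $H_1(Y;\Z)$. By general position it is nowhere tangent to $X$. Thickening it in the direction normal to $C$ and $X$ gives annuli transverse to $X$. By duality, $H^2(Y,Y\setminus C)\to H^2(Y)$ is identified with the surjection $H_1(C)\to H_1(Y)$. So the second property holds as soon as $D'\supset C$.

For the first property we use disjoint local sections, as in \cite{Wil}. Choose finitely many small transverse discs whose interiors together meet every orbit segment of duration $1$, and add them to the annuli one at a time. Each point of a new disc can be moved off the surface already built by flowing for a short time. We can thus cover the disc by the interiors of finitely many smaller ones, and flow these for short, pairwise distinct times so that they avoid that surface and each other. This produces $D$. Compactness gives $D'$ and $T$.
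\end{proof}

\begin{prop}\label{prop:collar}
Let a formal solution $\eta$ be holonomic near a Runge domain $K$, and let the domain $L$ be the union of $K$ and an exterior collar of $\partial K$. For every $\varsigma>0$ there is a homotopy, $\varsigma$-small on $K$, from $\eta$ to a formal solution $\eta'$ such that
\begin{itemize}
\item $\eta'$ is holonomic near $L$,
\item every path from $K$ to $\partial L$ has length at least $1$ for the metric $|\eta'|g$.
\end{itemize}
\end{prop}

\begin{proof}
Identify an open exterior collar of $\partial K$, slightly larger than the given one, with $Y\times[-1,\infty)$. Call the second coordinate $r$, and set $r=-1$ on $K$. We can arrange that $L=\{r\le1\}$ and that $\eta$ is holonomic near $\{r\le0\}$. Using the gradient flow of $r$, we can also arrange that $\partial_r$ is orthogonal to $Y$. We identify $Y$ with $\{r=0\}$.

Let $X$ span the kernel of $\eta|_Y$, with the sign for which $Xt>0$ is equivalent to $dr\wedge dt\wedge\eta>0$. Apply Lemma \ref{lm:section}. Take flow box coordinates $(z,\theta)\in D\times(-2\theta_0,2\theta_0)$ with $X=\partial_\theta$ and $\theta_0<1/2$. Below we choose, in this order, a large number $R$, a form $\omega_0$, a thickness $\varepsilon$, and the parameters $\epsilon$, $\Gamma$ of Proposition \ref{prop:prod}. The constants $c,C>0$ are independent of all of them.

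\medskip\noindent\emph{Step 1: the function $t$.}
Choose non-negative functions $b_1,\ell,b_2$ with compact support in the interior of $D$, such that
$$b_1>0\text{ on }D',\qquad \ell\le3,\quad \ell=3\text{ on }\supp b_1,\qquad b_2>0\text{ on }\supp\ell .$$
Let $\kappa$ be non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[T+3,\infty)$, with $\kappa'<0$ on $[2,T+2]$. With $\Phi$ the flow of $X$, set
$$t_0(y)=\sum_{u>0,\ \Phi_u(y)\in D}\kappa(u)\,(b_1-b_2)(\Phi_u(y)).$$
This function is smooth off $D$, where $Xt_0=-\sum\kappa'(u)(b_1-b_2)(\Phi_u(y))$. After multiplying $b_2$ by a small constant, we have $Xt_0\ge c$. In the flow box, $t_0=t_1-(b_1-b_2)(z)\mathbf 1_{\theta\ge0}$ with $t_1$ smooth.

Let $\chi_1,\chi_2$ be smooth and non-decreasing from $0$ to $1$, with $\supp\chi_1'\subset[-1,1]$, $\supp\chi_2'\subset[-3,3]$, and $\chi_2'>0$ on $[-2,2]$. Define a smooth function $t$ on $Y$ by $t=t_0$ outside the flow box, and inside it by
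$$t=t_1-b_1(z)\chi_1(\theta/\varepsilon)+b_2(z)\chi_2(\theta/\varepsilon).$$
Then
\begin{equation}\label{dt}
dt=\xi+\varepsilon^{-1}(b_2\chi_2'-b_1\chi_1')\,d\theta,\qquad |\xi|\le C,\quad \xi(X)\ge c .
\end{equation}

\medskip\noindent\emph{Step 2: the fins.}
Let $0\le\chi_3\le1$ be supported in $(\frac12,1)$ and equal to $1$ on $[0.6,0.9]$. Set
$$\tilde\theta=\theta-\theta_0\chi_3(r)\sin(Rr),\qquad H=\{z\in D,\ \tilde\theta=0,\ 0\le r\le5\},$$
and use $(z,r)$ as coordinates on $H$. The oscillation serves only for the length estimate.

Let $\varrho$ be non-decreasing and small on $[0,5]$, equal to $r$ near $0$, and constant for $r\ge\frac12$. Let $\tilde\omega$ be the pull-back of $\eta$ to $H$ by the map $(z,r)\mapsto(z,\theta=0,\varrho(r))$. This form is closed, equals $\eta|_H$ near $r=0$, and restricts to an area form on each level of $r$. Its kernel is spanned by a field $Z$ with $Zr=1$, and $Z=\partial_r$ for $r\ge\frac12$. As $\varrho$ is small, the orbits of $Z$ starting near $\supp\ell$ reach $r=5$ without meeting $\partial D\times[0,5]$. In the coordinates $(z,r)$, neither $\tilde\omega$ nor $Z$ depends on $R$.

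Integration in $r$ extends the given primitive of $\tilde\omega-\beta|_H$ from a neighborhood of $r=0$ to $H$. The set $\{r\le0\}\cup H$ is Runge. By Lemma \ref{lm:attach} there is a self-dual form $\omega_0=\beta+da_0$ on $M$, as $\mathcal C^1$-close as we wish to $\eta$ on $\{r\le0\}$, with $\omega_0|_H$ as $\mathcal C^1$-close as we wish to $\tilde\omega$. In particular $\omega_0$ is symplectic near $\{r\le0\}\cup H$, and $|\omega_0|\ge c$ near $H$.

\medskip\noindent\emph{Step 3: the function $x$.}
Near $H$, let $V$ be the Hamiltonian vector field of $\tilde\theta$ for $\omega_0$. It preserves $\tilde\theta$, and along $H$ it spans the kernel of $\omega_0|_H$. Thus $Vr\neq0$. For a point on an orbit of $V$ issued from $Y$ near $\supp\ell$, let $\hat z$ be the $z$-coordinate of the starting point. On $H$, the map $\hat z$ is $\mathcal C^1$-close to the analogous map for $Z$. In particular $\partial_r\hat z$ is as small as we wish for $r\ge1$. Set
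$$G=\ell(\hat z)\,\chi(\tilde\theta/\varepsilon),$$
extended by zero. For small $\varepsilon$ this is a smooth function near $Y\times[0,5)$, with $|\partial_rG|\le\frac12$ for $r\ge1$. Define
$$x(y,r)=r-G(y,\varrho_1(r)),$$
where $\varrho_1(r)=r$ for $r\le4$, $0\le\varrho_1'\le1$, and $\sup\varrho_1<5$.

We have $\partial_rx>0$ for $r\ge1$, and $Vx=Vr\ne0$ on $\supp G\cap\{r\le4\}$. So $x$ has no critical point, and $x-r$ is bounded. For small $x_0>0$, the flow of $\nabla x/|\nabla x|^2$ therefore identifies $\{x>-2x_0\}$ with $(-2x_0,\infty)\times S$, where $S=\{x=0\}$, and $\partial_x$ is orthogonal to $S$. For small $\varepsilon$, the form $\omega_0$ has no zero on the closed inner side of $S$, which we denote by $\{x\le0\}$.

\medskip\noindent\emph{Step 4: verification of Hypothesis \ref{hyp}.}
The hypersurface $S$ is obtained by moving each point $(z,\theta)\in Y$ along $V$ up to the height $r=\ell(z)\chi(\theta/\varepsilon)$. We use this to identify $S$ with $Y$. Let $\mathsf s(z,\theta)$ be the time of travel. It is supported in $\supp\ell\times[-2\varepsilon,2\varepsilon]$, and $\partial_z\mathsf s$ is bounded as $\varepsilon\to0$. Since the flow of $V$ preserves $\omega_0$ and $\tilde\theta$,
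\begin{equation}\label{omS}
\omega_0|_S=\omega_0|_Y\pm d\mathsf s\wedge d\theta .
\end{equation}

Set $N=S\cap\{r<2\}$. On $N$ we have $b_1\chi_1'=0$, because $r=3$ on the support of this function. As $\omega_0$ is close to $\eta$ on $Y$, both $\xi\wedge\omega_0|_Y$ and $d\theta\wedge\omega_0|_Y$ are uniformly positive. The form $dt\wedge d\mathsf s\wedge d\theta$ is bounded as $\varepsilon\to0$, and it is supported where $b_2\chi_2'\ge c$. By \eqref{dt} and \eqref{omS}, $dt\wedge\omega_0|_S>0$ on $N$ for small $\varepsilon$. Hence $t$ has no critical point on $N$, and
$$\langle\omega_0,\nu\rangle>0\qquad\text{on }\{0\}\times N .$$

Moreover $N\subset Y\setminus D'$, so every class in $H^2(S)$ vanishes on $N$. A compact component of a level set of $t|_N$ would have non-zero $\omega_0$-area, so there is none. The bundle $\ker dt$ is isomorphic to the restriction to $N$ of the oriented plane bundle $TS/\ker(\omega_0|_S)$. Its Euler class vanishes, so it is trivial. Hypothesis \ref{hyp} holds.

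\medskip\noindent\emph{Step 5: addition of the waves.}
Let $N_0=S\cap\{r\le\frac32\}$ and $Q=[-x_0,2]\times N_0$. Since $g(\nabla x,\nabla r)>0$ for $r\ge1$, a gradient line of $x$ followed backward from $\{r\le\frac54\}$ stays in this set. Therefore $Q$ contains $\{r\le\frac54,\ x\ge-x_0\}$ if $x_0$ is small.

Choose $C_0$ such that, near $\{0\}\times N_0$, the cone $\mathcal K$ contains the closed ball of center $\omega_0$ and radius $\frac12\langle\omega_0,\nu\rangle$. Take $a_1$ from Proposition \ref{prop:prod}, with $\epsilon<x_0/2$. Let $\chi_4(x)$ vanish for $x\le-\frac34x_0$ and equal $1$ for $x\ge-\frac12x_0$. By (i), $d^-(\chi_4a_1)$ is $O(1/\Gamma)$ in $\mathcal C^1$. By \eqref{dir} it equals $d^-a_2$ on $\{r\le\frac54\}$, with $a_2=O(1/\Gamma)$ in $\mathcal C^1$. The form
$$\omega=\omega_0+d(\chi_4a_1-a_2)$$
is self-dual on $\{r\le\frac54\}$, and $\omega-\beta$ is exact. For large $\Gamma$, properties (i), (ii) and (iii) give respectively
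\begin{equation}\label{three}
\omega=\omega_0+O(1/\Gamma)\ \ (x\le-\epsilon),\qquad
|\omega|\ge\tfrac14\langle\omega_0,\nu\rangle\ \ (|x|\le\epsilon),\qquad
|\omega|\ge\Gamma/2\ \ (x\ge\epsilon).
\end{equation}
So $\omega$ has no zero, and it is as close as we wish to $\eta$ on $K$. The domain $\{r\le\frac54\}$ deformation retracts onto $K$. The linear homotopy from $\eta$ to $\omega$ over $K$ therefore extends to a homotopy from $\eta$ to $\omega$ over this domain. Extending it to $M$ gives $\eta'$, equal to $\omega$ near $L$.

\medskip\noindent\emph{Step 6: the length estimate.}
We claim that $|\omega|\ge c/R$ on the shell $\{\frac12\le r\le1\}$. By \eqref{three}, and since $|\omega_0|\ge c$ near $H$, it suffices to show that $\langle\omega_0,\nu\rangle\ge c/R$ on $N\cap\{r>0\}$, and then to take $\epsilon$ small and $\Gamma$ large.

The quantity $\langle\omega_0,\nu\rangle=\omega_0(e_3,e_4)$ is the ratio of $\omega_0$ to the Riemannian area form on the level surfaces of $t$ in $S$. Put $v=\theta/\varepsilon$. On $N\cap\{r>0\}$ we have $\partial_vt\ge c$ and $|\partial_zt|\le C$, so these surfaces are local graphs $v=v(z)$ with slope at most $C$. By \eqref{omS}, the density of $\omega_0$ on them with respect to $dz$ is at least $c$ for small $\varepsilon$. Along them, the ambient coordinates $z$, $r$ and $\tilde\theta$ have derivatives bounded by $C$. The ambient coordinate $\theta$ has derivatives bounded by $CR$. Only one of the four coordinates $(z,\theta,r)$ is thus stretched, and the area density is at most $CR$. This proves the claim.

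A path from $K$ to $\partial L$ contains an arc that crosses the shell and stays in it. Let $\mathcal U=\{z\in\operatorname{int}D,\ |\tilde\theta|<\theta_0/2\}$. If the arc stays in $\mathcal U$, then $\theta$ passes from $-\theta_0/2$ to $\theta_0/2$ at least $cR$ times along it. Its length for $|\omega|g$ is then at least $cR\cdot(c/R)^{1/2}$, which exceeds $1$ if $R$ was chosen large. Suppose now that the arc leaves $\mathcal U$. The part of the shell where $x\le\epsilon$ is a compact subset of $\mathcal U$. So the arc has a piece in $\{x\ge\epsilon\}$ whose $g$-length is bounded below independently of $\Gamma$. By \eqref{three}, its length for $|\omega|g$ exceeds $1$ for large $\Gamma$.
\end{proof}

\subsection{The general case}\label{ssec:gen}

The two extension results combine into the main statement.

\begin{thm}\label{main}
Let $(M,g)$ be a connected, non-compact, oriented Riemannian four-manifold without boundary. Let $\mathfrak c\in H^2(M;\R)$, and let $\eta$ be a self-dual two-form without zeros. There is a closed self-dual two-form $\omega$ without zeros such that
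\begin{itemize}
\item $\omega$ represents $\mathfrak c$,
\item $\omega$ is homotopic to $\eta$ through self-dual forms without zeros,
\item the almost K\"ahler metric $|\omega|\,g$ is complete.
\end{itemize}
If $\eta$ is closed near a Runge domain $K$ and represents the restriction of $\mathfrak c$ to $K$, then $\omega$ can be taken arbitrarily close to $\eta$, uniformly on $K$.
\end{thm}

\begin{proof}
Set $K_0=K$, or $K_0=\emptyset$ if no domain is given. Then $\eta_0=\eta$ is holonomic near $K_0$. By Appendix \ref{app:top}, $M$ is exhausted by Runge domains $K_0\subset K_1\subset\cdots$, where $K_{j+1}$ is obtained from $K_j$ by attaching at most one handle of index at most three, followed by a collar.

Suppose that $\eta_j$ is holonomic near $K_j$. If there is a handle, apply Proposition \ref{prop:handle}. The new formal solution is holonomic near a thin regular neighborhood of the union of $K_j$ and the core, and $K_{j+1}$ is this neighborhood together with a collar. In both cases Proposition \ref{prop:collar} then gives $\eta_{j+1}$, holonomic near $K_{j+1}$. It is joined to $\eta_j$ by a homotopy that is $\varsigma_j$-small on $K_j$. Every path from $K_j$ to $\partial K_{j+1}$ has length at least $1$ for $|\eta_{j+1}|g$.

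Choose the $\varsigma_j$ successively so that $\sum_{l\ge j}\varsigma_l<\frac12\min_{K_j}|\eta_j|$ for every $j$, with a total sum as small as desired. Then $\eta_j$ converges locally uniformly to a self-dual form $\omega$, and $|\omega|\ge\frac12|\eta_j|$ on $K_j$. Closed self-dual forms are harmonic, so the convergence holds in $\mathcal C^\infty$ on compact sets. Hence $\omega$ is closed and has the same periods as $\beta$. The concatenation of the homotopies converges locally uniformly as well, and joins $\eta$ to $\omega$. Finally, a divergent path crosses infinitely many of the sets $K_{j+1}\setminus K_j$. Each crossing has length at least $1/\sqrt2$ for $|\omega|g$, so this metric is complete.
\end{proof}

\begin{cor}\label{cor}
Every conformal class on a connected, non-compact, oriented four-manifold contains a complete almost K\"ahler metric inducing the given orientation.
\end{cor}

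\begin{proof}
The manifold has the homotopy type of a complex of dimension at most three. The only obstruction to a section of $\Lambda^+$ without zeros is thus its Euler class. This class is the integral Bockstein of $w_2(\Lambda^+)=w_2(M)$, which vanishes for every oriented four-manifold, compact or not \cite[Section 5.7]{GS}. So Theorem \ref{main} applies.
\end{proof}

\section{Examples}

Corollary \ref{cor} requires no assumption on curvature, analyticity or topology at infinity. It covers in particular the following cases.
\begin{itemize}
\item Every metric on $\R^4$, or on an exotic $\R^4$, is conformal to a complete almost K\"ahler metric.
\item A closed oriented Riemannian four-manifold with $b_+=0$ has no non-zero closed self-dual form. After removing one point, it has one without zeros. The same holds for the anti-self-dual examples of \cite{BL}.
\item Every connected open subset of Euclidean $\R^4$ carries a complete conformally flat almost K\"ahler metric. So does every connected non-compact oriented hyperbolic four-manifold.
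\end{itemize}

\section{Conclusion}

On an open four-manifold, prescribing the conformal structure adds no obstruction to the existence of a compatible symplectic form. The two parts of the proof were the following.
\begin{enumerate}
\item Construction
\begin{enumerate}
\item Waves of size $e^{\lambda\varphi}$ were built on the sheets $\{t=j\delta\}$ from a triangular system.
\item The odd waves were tilted, and adjusted so that they have the same modulus as their neighbors only where these have a prescribed phase.
\item A Carleman estimate turned their sum into an exact self-dual form.
\end{enumerate}
\item Non-vanishing
\begin{enumerate}
\item Where two waves nearly cancel, the remainder points in the direction of $\nu$. The sum thus has no zero and cannot cancel a background form with a positive component along $\nu$.
\item Fins made this positivity available on the boundary of an arbitrary Runge domain, and long fins gave completeness.
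\item Handles were crossed by convex integration on hypersurfaces.
\end{enumerate}
\end{enumerate}
The method gives no control on the growth of $\omega$, or on the curvature of $|\omega|g$, at infinity. It leaves open which conformal classes contain an almost K\"ahler metric of bounded geometry.

\appendix

\section{Elliptic equations}\label{app:ell}

\paragraph{Approximation.}
Let $\mathcal D$ be an elliptic operator between bundles of equal rank on a connected non-compact manifold, and suppose that its adjoint has the unique continuation property. Then $\mathcal D$ is surjective on smooth sections, and every solution of $\mathcal Da=0$ near a Runge compact set is a $\mathcal C^\infty$ limit, on that set, of global solutions \cite{Lax,Mal}. By Aronszajn's theorem \cite{Aro} this applies to $P$ and to $d^*\oplus d^-$. A solution of $d^-a=0$ near a compact set also satisfies $d^*a=0$ after adding an exact form, which does not change $da$.

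\paragraph{A right inverse of $d^-$.}
On a domain of a connected non-compact manifold, the Dirichlet problem for $P$ has no kernel. Indeed, an element $\Sigma$ of the kernel satisfies $d^*\Sigma=0$ by integration by parts, hence also $d\Sigma=0$. Its extension by zero is then harmonic, and vanishes by unique continuation. Taking $a=d^*P^{-1}\gamma$ and using Schauder estimates, every smooth section $\gamma$ of $\Lambda^-$ on the domain can be written
\begin{equation}\label{dir}
\gamma=d^-a,\qquad \|a\|_{\mathcal C^l}\le C_l\|\gamma\|_{\mathcal C^l}\quad(l\ge1).
\end{equation}

\paragraph{Solvability with a weight.}
Suppose that, on the closure of a relatively compact open set $U$, we have $d\varphi\ne0$ and
\begin{equation}\label{convex}
\nabla^2\varphi(\nabla\varphi,\nabla\varphi)+\nabla^2\varphi(\xi,\xi)>0\qquad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi| .
\end{equation}
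The Carleman estimate of \cite[Section 8.3]{Hor} states that, for large $\lambda$ and $v\in\mathcal C_c^\infty(U)$,
$$\lambda^3\|e^{\lambda\varphi}v\|_{L^2}^2+\lambda\|e^{\lambda\varphi}\nabla v\|_{L^2}^2\le C\|e^{\lambda\varphi}\Delta v\|_{L^2}^2 .$$
Terms of lower order are absorbed, so the estimate also holds for $P$. By duality, $P\Sigma=F$ has a solution on $U$ with $\|e^{-\lambda\varphi}\Sigma\|_{L^2}\le C\|e^{-\lambda\varphi}F\|_{L^2}$. Interior regularity for $e^{-\lambda\varphi}Pe^{\lambda\varphi}$, and the inclusion $H^6\subset\mathcal C^3$, give for compact $Q\subset U$
\begin{equation}\label{solve}
\|e^{-\lambda\varphi}\Sigma\|_{\mathcal C^3(Q)}\le C\lambda^{n_0}\|e^{-\lambda\varphi}F\|_{\mathcal C^4(U)},
\end{equation}
with an absolute exponent $n_0$.

\section{Differential topology}\label{app:top}

\paragraph{Phillips' theorem.}
On a manifold without boundary and without compact components, every one-form without zeros is homotopic, through such forms, to the differential of a function \cite{Phi}.

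\paragraph{Gromov's theorem on ample relations.}
Let $\mathcal R$ be an open subset of the space of one-jets of sections of a vector bundle. Suppose that $\mathcal R$ is ample: each connected component of its intersection with a principal subspace has that subspace as convex hull. Then a formal solution of $\mathcal R$ that is holonomic near a closed set is homotopic, among formal solutions and relative to a neighborhood of that set, to a holonomic one \cite{Gro,EM}.

\paragraph{Handle decompositions.}
A connected non-compact four-manifold can be exhausted by Runge domains, starting from any given one. Each component of the region between two consecutive domains meets the outer boundary. The region therefore has a handle decomposition without handles of index four \cite[Theorem 8.1]{Mil}. The intermediate domains are again Runge, because a Morse function has a local maximum in every relatively compact component of the complement of a sublevel set.

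\begin{thebibliography}{99}
\bibitem{AB} S. Alinhac and M. S. Baouendi, A non uniqueness result for operators of principal type, \emph{Math. Z.} 220 (1995), 561--568.
\bibitem{Aro} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.
\bibitem{BL} C. J. Bishop and C. LeBrun, Anti-self-dual 4-manifolds, quasi-Fuchsian groups, and almost-K\"ahler geometry, \emph{Comm. Anal. Geom.} 28 (2020), arXiv:1708.03824.
\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the h-principle}, American Mathematical Society, 2002.
\bibitem{For} F. Forstneri\v c, Noncritical holomorphic functions on Stein manifolds, \emph{Acta Math.} 191 (2003), 143--189.
\bibitem{GS} R. E. Gompf and A. I. Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.
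\bibitem{GW} R. E. Greene and H. Wu, Embedding of open Riemannian manifolds by harmonic functions, \emph{Ann. Inst. Fourier} 25 (1975), 215--235.
\bibitem{Gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{GN} R. C. Gunning and R. Narasimhan, Immersion of open Riemann surfaces, \emph{Math. Ann.} 174 (1967), 103--108.
\bibitem{Hon} K. Honda, Transversality theorems for harmonic forms, \emph{Rocky Mountain J. Math.} 34 (2004), 629--664.
\bibitem{Hor} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.
\bibitem{IGS} L.-M. Imbert-G\'erard and G. Sylvand, A roadmap for Generalized Plane Waves and their interpolation properties, \emph{Numer. Math.} 149 (2021), arXiv:1907.08309.
\bibitem{JX} L. P. Jorge and F. Xavier, A complete minimal surface in $\R^3$ between two parallel planes, \emph{Ann. of Math.} 112 (1980), 203--206.
\bibitem{KS} Y. Kusunoki and Y. Sainouchi, Holomorphic differentials on open Riemann surfaces, \emph{J. Math. Kyoto Univ.} 11 (1971), 181--194.
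\bibitem{Lax} P. D. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, \emph{Comm. Pure Appl. Math.} 9 (1956), 747--766.
\bibitem{LeB} C. LeBrun, Yamabe constants and the perturbed Seiberg--Witten equations, \emph{Comm. Anal. Geom.} 5 (1997), 535--553.
\bibitem{Mal} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, \emph{Ann. Inst. Fourier} 6 (1956), 271--355.
\bibitem{McD} D. McDuff, Applications of convex integration to symplectic and contact geometry, \emph{Ann. Inst. Fourier} 37 (1987), 107--133.
\bibitem{Mil} J. Milnor, \emph{Lectures on the h-cobordism theorem}, Princeton University Press, 1965.
\bibitem{Phi} A. Phillips, Submersions of open manifolds, \emph{Topology} 6 (1967), 171--206.
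\bibitem{Pli} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, \emph{Bull. Acad. Polon. Sci.} 11 (1963), 95--100.
\bibitem{Ral} J. Ralston, Gaussian beams and the propagation of singularities, in \emph{Studies in partial differential equations}, MAA Stud. Math. 23 (1982), 206--248.
\bibitem{Tau} C. H. Taubes, The Seiberg--Witten invariants and symplectic forms, \emph{Math. Res. Lett.} 1 (1994), 809--822.
\bibitem{Wil} F. W. Wilson, On the minimal sets of non-singular vector fields, \emph{Ann. of Math.} 84 (1966), 529--536.
\end{thebibliography}

\end{document}
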